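# Lower Bounds for Approximating Polytopes from Low-Degree Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that lower bounds against low-degree polynomials imply lower bounds against all linear and semidefinite extended formulations. Suppose that polynomials of degree $D$ cannot distinguish a random objective with independent coordinates from one with a planted solution. Then no semidefinite relaxation of size $2^{D^{\Omega(1)}}$ can reliably certify a bound below the value that the planted solution retains under slight noise. Under stronger noise, the size bound improves to $2^{\Omega(D)}$.

As a consequence, approximating the stable set polytope of an $N$-vertex graph within a factor $\alpha$ requires size $2^{N/\alpha^{2+o(1)}}$ in the worst case. This is tight for both linear and semidefinite programs. In particular, the best factor achievable in polynomial size is $N^{1/2-o(1)}$. We also obtain lower bounds at the factor $n^{1/4}$ for Densest $k$-Subgraph, and up to the Kesten–Stigum threshold for coloring random graphs. The main ingredient is that, after noise, a function with positive semidefinite values is exponentially close to such a function of low degree.

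## 1 Introduction

An *extended formulation* of a polytope $P\subseteq\mathbb R^d$ is a polytope that maps linearly onto $P$. The *extension complexity* $\mathsf{xc}(P)$ is the least number of facets that such a polytope can have. Semidefinite programs give a more powerful notion. For a convex set $Q$, let $\mathsf{xc}_{\rm psd}(Q)$ be the least $r\ge1$ such that $Q$ is an affine image of an affine slice of the cone $\mathbb S^r_+$ of $r\times r$ positive semidefinite (psd) matrices. Lower bounds on $\mathsf{xc}_{\rm psd}$ also apply to $\mathsf{xc}$.

The program begun by Yannakakis [Yan91] led to exponential lower bounds for exact formulations of the traveling salesman polytope [FMP+15] and the matching polytope [Rot17]. For optimization, one also wants to know how size trades against accuracy. Sinha determined this trade-off for linear formulations of the matching polytope $P_{MAT}$ on $n$ vertices.

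**Theorem 1.1** ([Sin18]). *For $2/n\le\varepsilon\le1$, every polytope $Q$ with $P_{MAT}\subseteq Q\subseteq(1+\varepsilon)P_{MAT}$ has $\mathsf{xc}(Q)\ge\binom{n}{c/\varepsilon}$, where $c>0$ is an absolute constant.*

The matching polytope is the stable set polytope of a line graph. We ask for the trade-off for an arbitrary graph $G$ on $N$ vertices, or equivalently for matchings in an arbitrary hypergraph with $N$ edges. Let $\mathsf{STAB}(G)$ be the convex hull of the indicator vectors of the stable sets. A convex set $Q$ is an *$\alpha$-approximation* if
$$\mathsf{STAB}(G)\subseteq Q\subseteq\alpha\,\mathsf{STAB}(G).$$

The set $Q$ may depend on $G$ in any way, and this freedom is useful. Bazzi, Fiorini, Pokutta and Svensson [BFPS19], building on work of Feige and Jozeph, observed that every graph has an $O(\sqrt N)$-approximation of linear size. The same idea gives an $\alpha$-approximation with
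$$\mathsf{xc}(Q)\le O(N)\cdot2^{O(N\log\alpha/\alpha^2)}\tag{1.1}$$
for every $\alpha\ge4$ (see Appendix A). They also proved that linear programs of polynomial size cannot achieve a constant factor. We know of no earlier lower bound approaching $\sqrt N$, even for linear programs.

The usual route to such bounds is to prove a lower bound for a hierarchy of relaxations and then lift it to all formulations. The first step is often difficult, and the second enlarges the instance, which spoils exponents such as $1/2$. In average-case complexity, thresholds are instead *predicted* by a short calculation with low-degree polynomials [HS17, KWB19]. We show that this calculation already proves a lower bound against every formulation.

### 1.1 Our Results

We first state the answer for stable sets. It shows that (1.1) is essentially optimal, and that semidefinite programs do no better in the worst case.

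**Theorem 1.2.** *There is an absolute constant $C$ such that, for all $N\ge2$ and $\alpha\ge4$, there is an $N$-vertex graph $G$ for which every $\alpha$-approximation $Q$ of $\mathsf{STAB}(G)$ satisfies*
$$\log\mathsf{xc}_{\rm psd}(Q)\ \ge\ \frac{N}{\alpha^2\,2^{C\sqrt{\log\alpha\,\log\log\alpha}}}.$$

Thus the best worst-case factor is $N^{1/2-o(1)}$ at polynomial size. At size $2^{N^\beta}$, for fixed $0<\beta<1$, it is $N^{(1-\beta)/2\pm o(1)}$.

Theorem 1.2 follows from a general theorem. A *planted model* for a polytope $P\subseteq\mathbb R^d$ consists of:

* a product probability space $(\Omega,\nu)$ of instances, with $m$ coordinates, each taking at most $K$ values ($K\ge2$), all with positive probability;
* an objective $w:\Omega\to\mathbb R^d$, with $|\langle w(b),x\rangle|\le H$ for all $b\in\Omega$ and $x\in P$;
* an arbitrary distribution $\mu$ on pairs $(b,x)$, where $b\in\Omega$ and $x$ is a vertex of $P$.

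A function on $\Omega$ has *degree at most $D$* if it is a sum of functions that each depend on at most $D$ coordinates. The *low-degree advantage* is
$$\mathsf{Adv}_D=\max\{\mathbb E_\mu[f(b)]\ :\ \deg f\le D,\ \mathbb E_\nu[f^2]\le1\}.$$
Draw $(b,x)$ from $\mu$, and form $b'$ by keeping each coordinate of $b$ independently with probability $\rho$ and otherwise resampling it from its marginal under $\nu$. The *noisy planted value* is $\mathsf{val}_\rho=\mathbb E\langle w(b'),x\rangle$.

**Theorem 1.3.** *There is an absolute constant $c_0>0$ with the following property. Consider a planted model for $P\subseteq\mathbb R^d$ with $\deg w\le D/2$. Suppose that the integers $D,L\ge1$ and the number $0\le\rho<1$ satisfy one of these conditions:*

*(a) $D\ge10^6L^5/(1-\rho)^4$;*

*(b) $D\ge4L$, $L\le m$ and $\rho\le c_0/\log(emK/L)$.*

*Let $Q\supseteq P$ have $\mathsf{xc}_{\rm psd}(Q)\le r$. Let $|\theta|\le H$, and put $\delta=\Pr_{b\sim\nu}[\sup_{y\in Q}\langle w(b),y\rangle>\theta]$. Then*
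$$\mathsf{val}_\rho\ \le\ \theta+500\,dH\sqrt{\mathsf{Adv}_D}\,\big(\delta^{1/4}+r^42^{-L}\big).$$

Typically $\theta<\mathsf{val}_\rho$, and $d$, $\mathsf{Adv}_D$ and $H/(\mathsf{val}_\rho-\theta)$ are polynomial in the instance size $n$. Then either $r\ge2^{L/4}/n^{O(1)}$, or $Q$ fails to certify the bound $\theta$ on an inverse-polynomial fraction of random instances. Condition (a) allows arbitrarily small noise, while condition (b) gives an exponent linear in $D$. We do not know whether both can be had at once.

We give two further applications. For $k=\lfloor\sqrt n\rfloor$, let $P_{DkS}\subseteq\mathbb R^{\binom{[n]}2}$ be the convex hull of the edge sets of the $k$-cliques in the complete graph on $[n]$. Maximizing the edge indicator of a graph over $P_{DkS}$ is the Densest $k$-Subgraph problem.

**Corollary 1.4.** *Let $n$ be large and $\alpha\ge1$. Suppose that $Q\supseteq P_{DkS}$ and that, for every graph, the value over $Q$ is at most $\alpha$ times the value over $P_{DkS}$. Then*
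$$\log\mathsf{xc}_{\rm psd}(Q)=\Omega\big(\sqrt n/(\alpha^2\log^4n)\big).$$

A factor $n^{1/4-\varepsilon}$ therefore requires size $2^{n^{2\varepsilon-o(1)}}$. The exponent $1/4$ is the one achieved by the algorithm of Bhaskara et al. [BCC+10].

Next fix $k\ge2$. Let $P_{COL}\subseteq\mathbb R^{[n]\times[n]}$ be the convex hull of the vectors $(\mathbf 1[z_u\ne z_v])_{u,v}$ for $z\in[k]^n$. The objective is the number of properly colored edges.

**Corollary 1.5.** *Fix $0<\Delta<(k-1)^2$ and $\varepsilon>0$, and let $n$ be a large multiple of $k$. Let $Q\supseteq P_{COL}$ have $\mathsf{xc}_{\rm psd}(Q)\le2^{n^{1/6}}$. On a multigraph with $m=\lfloor\Delta n/2\rfloor$ edges drawn independently and uniformly from $[n]\times[n]$, the value over $Q$ is at least $(1-\varepsilon)m$ with probability $1-e^{-\Omega(n)}$.*

By a union bound, the true optimum is typically at most $(1-\Omega(1))m$ once $\Delta>2k\ln k$.

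### 1.2 Other Related Work

Chan, Lee, Raghavendra and Steurer [CLRS16] and Kothari, Meka and Raghavendra [KMR17] lifted Sherali–Adams lower bounds to general linear programs. Lee, Raghavendra and Steurer [LRS15] lifted sum-of-squares lower bounds to general semidefinite programs. The idea of replacing a psd factor by a low-degree square comes from [LRS15]. Braverman and Moitra [BM13] proved a gap of $n^{1-\varepsilon}$ for cliques in a different model, where one linear program must serve all graphs.

Two recent papers prove exponential semidefinite lower bounds: OpenAI [OAI26] for the matching polytope, and Kothari and Lin [KL26] for constraint satisfaction problems. We use neither, and we have not compared their proofs with ours, so there may be overlap with the methods of Section 6. For constant $\alpha$, results of this kind may yield Theorem 1.2 by reductions. The content of that theorem is its dependence on $\alpha$.

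The expectation that low-degree lower bounds imply sum-of-squares lower bounds grew out of [BHK+19], and is known as the pseudo-calibration conjecture [HKP+17, RSS18]. Hopkins et al. [HKP+17] reduced sum-of-squares to spectral algorithms for problems that tolerate noise. Brown-Cohen and Raghavendra [BR20] used pseudo-calibration against general linear programs for random constraint satisfaction. Theorem 1.3 proves a form of the conjecture for all semidefinite programs in which the random instance enters through the objective. It does not cover relaxations whose constraints depend on that instance.

The graphs in Theorem 1.2 come from the reduction of Feige et al. [FGL+96], applied to sparse linear constraints as in Tulsiani's integrality gaps [Tul09]. Sum-of-squares lower bounds for Densest $k$-Subgraph were proved in [JPRX23]. The low-degree calculations behind our two corollaries are variants of known ones [DMW25, HS17, BBK+21].

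### 1.3 Organization

Section 2 outlines the argument and states the main technical lemma. Section 3 passes from formulations to factorizations, and Section 4 collects notation and standard tools. Section 5 derives all the lower bounds from the lemma, which is proved in Section 6. The appendices contain the upper bound (1.1) and the proofs of the preliminary facts.

## 2 Overview of Techniques

Write $T_\rho$ for the noise operator on $\Omega$, and $\|F\|_q=(\mathbb E_\nu\|F(b)\|_F^q)^{1/q}$, where $\|\cdot\|_F$ is the Frobenius norm.

### 2.1 From a Relaxation to a Polynomial

If $Q$ certifies the bound $\theta$ on an instance $b$, duality gives psd matrices with
$$\theta-\langle w(b),x\rangle=\operatorname{Tr}(A(b)B(x)).$$
For a planted pair $(b,x)$ the left side is negative. This is no contradiction, because planted instances are rare under $\nu$ and need not have a certificate $A(b)$. Our plan is to extend the certificate to them.

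**Lemma 2.1.** *Let $\rho,D,L$ satisfy condition (a) or (b) of Theorem 1.3. For every $F:\Omega\to\mathbb S^s_+$ with $\operatorname{Tr}F(b)\le1$ for all $b$, there is $\widetilde F:\Omega\to\mathbb S^s_+$ of degree at most $D/2$ such that*
$$\|\widetilde F-T_\rho F\|_4\le3s\,2^{-L}.$$

Truncating $T_\rho F$ gives a good low-degree approximation, but destroys positivity. The lemma keeps positivity at *every* point of $\Omega$, including the planted points.

After replacing $A$ by $\widetilde A$, the error in the noisy form of the identity above has low degree in $b$ and is small under $\nu$. If low-degree polynomials have little advantage, it is also small under $\mu$. Positivity then bounds the noisy planted value. The error depends on $x$ as well, but it does so through a space of dimension $O(r^2)$. This lets us eliminate $x$ at a cost polynomial in $r$.

### 2.2 Low-Degree Positive Approximations

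For condition (a), suppose that $0\preceq F\preceq I$ and apply a little noise to obtain $X$. Then
$$X=X^2+(X-X^2).$$
The first term is close to the square of a low-degree matrix, because $X$ is smooth. The second term is psd and has norm at most $1/4$. We repeat on the second term, dividing the available noise among $L$ rounds.

For condition (b), we build a square root of $T_\rho F$ one coordinate at a time. Each step stores the dependence on that coordinate in a larger matrix. We show that a weighted Schatten norm does not increase, which forces the Fourier tail of the square root to decay exponentially. This induction is modeled on proofs of hypercontractivity, including the matrix-valued version in [BRW08].

## 3 Slack Matrices and Positive Semidefinite Factorizations

We use the factorization theorem for semidefinite lifts [GPT13, FMP+15], with a rescaling in the spirit of [BDP15]. A proof is in Appendix B.

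**Proposition 3.1.** *Let $P\subseteq Q$ and $\mathsf{xc}_{\rm psd}(Q)\le r$. Let $(a_b)_{b\in\mathcal G}$ be affine functions that are nonnegative on $Q$ and at most $2$ on $P$. Then for some $s\le r+1$ there are $A(b),B(x)\in\mathbb S^s_+$ such that, for all $b\in\mathcal G$ and all vertices $x$ of $P$,*
$$a_b(x)=\operatorname{Tr}(A(b)B(x)),\qquad\operatorname{Tr}A(b)\le1,\qquad\operatorname{Tr}B(x)\le2s.$$

The matrix $(a_b(x))$ is a slack matrix of $P$. We also use the immediate bound
$$\dim P\le\dim Q\le r^2.\tag{3.1}$$

## 4 Notation and Preliminaries

Logarithms are in base two unless written $\ln$. Expectations without a subscript are under $\nu$ when they concern functions on $\Omega$. Functions take values in a finite-dimensional Hilbert space, and matrices carry the Frobenius norm.

### 4.1 Product Spaces and Noise

For each coordinate $i$, choose a real orthonormal basis $(\chi_{i,y})_y$ of the functions of $b_i$, with $\chi_{i,0}=1$. The products $\chi_y(b)=\prod_i\chi_{i,y_i}(b_i)$ form an orthonormal basis on $\Omega$. Let $|y|$ be the number of nonzero entries of $y$. By Cauchy–Schwarz,
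$$\mathsf{Adv}_D^2=\sum_{|y|\le D}\big(\mathbb E_\mu\chi_y(b)\big)^2.$$

Let $f^{=k}$ be the part of $f$ with $|y|=k$, and define $f^{\le k}$ and $f^{>k}$ accordingly. For $z\in\mathbb C$, put $T_zf=\sum_kz^kf^{=k}$. For $\rho\in[0,1]$, the operator $T_\rho$ averages over the resampling described in Section 1.1. It preserves psd values, does not increase degree, and contracts every $L^q$ norm.

The next proposition is due to Stein [Ste70], and a bound of the type in (ii) to Bourgain [Bou80]. The lemma after it is a standard kind of consequence; compare [EI20]. Both are proved in Appendix B.

**Proposition 4.1.** *Let $2\le q<\infty$.*

*(i) If $|\arg t|\le\pi/q$, then $\|T_{e^{-t}}f\|_q\le\|f\|_q$.*

*(ii) For every $k$, $\|f^{=k}\|_q\le e^{qk}\|f\|_q$.*

**Lemma 4.2.** *For every $f$, every $0<\tau\le1$ and every integer $k\ge0$, there is $V$ of degree at most $k$, with values in the same space, such that $\|T_{e^{-\tau}}f-V\|_8\le2^{-k(\tau/10)^4}\|f\|_8$.*

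### 4.2 Matrix Inequalities

For $1<p\le2$, the function $X\mapsto\operatorname{Tr}X^p$ is convex on psd matrices, with gradient $pX^{p-1}$. Also, $0\preceq X\preceq Y$ implies $X^{p-1}\preceq Y^{p-1}$. These facts and Hölder's inequality for Schatten norms can be found in [Bha97].

**Proposition 4.3.** *For psd matrices $X,Y$ and $1<p\le2$,*
$$(p-1)\operatorname{Tr}\big(Y^{p-1}(X^{1/2}-Y^{1/2})^2\big)\le\operatorname{Tr}X^p-\operatorname{Tr}Y^p-p\operatorname{Tr}\big(Y^{p-1}(X-Y)\big).$$

The proof is in Appendix B.

**Proposition 4.4.** *Let $U,V$ be matrix-valued functions. If $U(b)$ has operator norm at most $1$ for all $b$ and $\|V-U\|_8\le\varepsilon$, then $\|VV^{\mathsf T}-UU^{\mathsf T}\|_4\le2\varepsilon+\varepsilon^2$.*

*Proof.* With $E=V-U$, the difference is $EU^{\mathsf T}+UE^{\mathsf T}+EE^{\mathsf T}$. Its norm is at most $2\|E\|_4+\|E\|_8^2$. ∎

**Proposition 4.5.** *A finite family of vectors spanning a space of dimension $k$ has $k$ members of which every member is a linear combination with coefficients in $[-1,1]$.*

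*Proof.* Choose $k$ members with the largest absolute determinant and apply Cramer's rule. ∎

## 5 Lower Bounds on Semidefinite Extension Complexity

In this section we assume Lemma 2.1.

### 5.1 The General Lower Bound

*Proof of Theorem 1.3.* Rescale so that $H=1$. Let $\mathcal G$ be the set of instances with $\sup_{y\in Q}\langle w(b),y\rangle\le\theta$, so that $\nu(\mathcal G)=1-\delta$. For a vertex $x$, put $h_x(b)=\theta-\langle w(b),x\rangle$. Then $|h_x|\le2$.

Apply Proposition 3.1, and set $A(b)=0$ outside $\mathcal G$. This gives
$$h_x(b)\,\mathbf 1_{\mathcal G}(b)=\operatorname{Tr}(A(b)B(x))\qquad\text{for all }b\in\Omega.$$
Let $\widetilde A$ be the approximation to $T_\rho A$ from Lemma 2.1, and define
$$g_x(b)=\operatorname{Tr}(\widetilde A(b)B(x))-(T_\rho h_x)(b).$$
Each $g_x$ has degree at most $D/2$. Its first term is nonnegative everywhere, so
$$\mathbb E_{(b,x)\sim\mu}[g_x(b)]\ge\mathsf{val}_\rho-\theta.\tag{5.1}$$

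**Claim 5.1.** *There are functions $f_i$ of degree at most $D/2$ such that $|g_x|\le\sum_i|f_i|$ for every vertex $x$, and $\sum_i\|f_i\|_4\le500d(\delta^{1/4}+r^42^{-L})$.*

Since $f_i^2$ has degree at most $D$,
$$\mathbb E_\mu|f_i|\le(\mathbb E_\mu f_i^2)^{1/2}\le\big(\mathsf{Adv}_D\,\|f_i^2\|_2\big)^{1/2}=\sqrt{\mathsf{Adv}_D}\,\|f_i\|_4.$$
Summing over $i$ and comparing with (5.1) proves the theorem. ∎

*Proof of Claim 5.1.* Write $g_x=u_x-v_x$, where
$$u_x=\operatorname{Tr}\big((\widetilde A-T_\rho A)B(x)\big),\qquad v_x=T_\rho(h_x\mathbf 1_{\Omega\setminus\mathcal G}).$$
Since $\|B(x)\|_F\le2s$, we have $\|u_x\|_4\le\varepsilon:=6s^22^{-L}$. Also $\|v_x\|_4\le2\delta^{1/4}$.

The function $v_x$ depends affinely on $x$. By Proposition 4.5, there are at most $d+1$ vertices $x_i$ such that $v_x=\sum_i\beta_i(x)v_{x_i}$ with $|\beta_i(x)|\le1$. Put
$$g'_x=g_x-\sum_i\beta_i(x)g_{x_i}=u_x-\sum_i\beta_i(x)u_{x_i}.$$
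The first expression shows that $g'_x$ has degree at most $D/2$. The second shows that $\|g'_x\|_4\le(d+2)\varepsilon$, and that $g'_x$ lies in the span of the entries of $\widetilde A-T_\rho A$.

Applying Proposition 4.5 again gives at most $s^2$ vertices $x'_j$ such that $|g'_x|\le\sum_j|g'_{x'_j}|$ for all $x$. Take the functions $g_{x_i}$ and $g'_{x'_j}$ as the family. Their norms sum to at most
$$(d+1)(\varepsilon+2\delta^{1/4})+s^2(d+2)\varepsilon\le4d\,\delta^{1/4}+30d\,s^42^{-L}.$$
The claim follows from $s\le2r$. ∎

### 5.2 The Stable Set Polytope

*Proof of Theorem 1.2.* We may assume that $\alpha$ exceeds a large absolute constant. Smaller values then follow by increasing $C$. Put $\Lambda=\sqrt{\log\alpha\log\log\alpha}$, and define
$$\ell=\lceil\log\alpha+2\log\log\alpha\rceil,\qquad t=2+2\left\lceil\sqrt{\log\alpha/\log\log\alpha}\right\rceil,\qquad q=\ell+\lceil t\log(2\ell)\rceil,$$
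$$\xi=\frac1{4q}\big(12q\,2^{q+\ell}\big)^{-2/(t-2)},\qquad n=\lfloor N/2^{q+\ell}\rfloor,\qquad m=2^\ell n,\qquad L=\lfloor\xi n\rfloor.$$
Then $q\le2\ell$, $2^{q+\ell}=\alpha^22^{O(\Lambda)}$ and $1/\xi=2^{O(\Lambda)}$.

Writing $r=\mathsf{xc}_{\rm psd}(Q)$, we will show that
$$L\le10+8\log r.\tag{5.2}$$
This suffices. Indeed, $r\ge2$ by (3.1), so
$$\xi N2^{-q-\ell}\le L+2\le20\log r.$$
If $L=0$, then (5.2) holds for any graph, so assume that $L\ge1$.

**Claim 5.2.** *There are linear maps $\sigma_1,\dots,\sigma_m:\mathbb F_2^n\to\mathbb F_2^\ell$, where $\sigma_j$ depends only on a set $S_j$ of at most $q$ variables, such that any $4L$ of the values $\sigma_j(z)$ are independent and uniform when $z$ is uniform.*

The graph $G$ has a vertex $(j,a)$ for each $j\in[m]$ and each assignment $a\in\mathbb F_2^{S_j}$. Two vertices are adjacent if their assignments disagree on some variable. There are at most $m2^q\le N$ vertices, and we add isolated vertices to reach $N$. Apart from these added vertices, every stable set is contained in one of the stable sets
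$$I_z=\{(j,z|_{S_j}):j\in[m]\},\qquad z\in\mathbb F_2^n.$$

Let $\nu$ be uniform on $\Omega=(\mathbb F_2^\ell)^m$, so $K=2^\ell$. Give vertex $(j,a)$ the weight $\mathbf 1[\sigma_j(a)=b_j]$, and give the added vertices weight zero. This objective $w(b)$ has degree one, and we may take $H=m$.

Under $\nu$, the weight of a fixed $I_z$ is binomial with mean $n$. It reaches $8n$ with probability at most $(e/8)^{8n}\le2^{-12n}$. Take a union bound over $z$ and use $Q\subseteq\alpha\,\mathsf{STAB}(G)$. For $\theta=8\alpha n$, this gives $\delta\le2^{-11n}$.

For the planted distribution, choose $z$ uniformly, and set $b_j=\sigma_j(z)$ and $x=\mathbf 1_{I_z}$. Claim 5.2 gives $\mathsf{Adv}_{4L}=1$. Take $\rho=c_0/\log(emK/L)$. Since $L\ge\xi n/2$, we have $\rho=\Omega(1/\log\alpha)$. For large $\alpha$,
$$\mathsf{val}_\rho\ge\rho m\ge\rho n\alpha\log^2\alpha\ge16\alpha n=2\theta.$$
Theorem 1.3(b), together with $m\le N$ and $L\le n$, now gives
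$$1\le\theta\le1000N^2r^42^{-L}.$$
Since $N\le r^2$ by (3.1), this proves (5.2). ∎

*Proof of Claim 5.2.* There is a matrix $M\in\mathbb F_2^{\ell\times q}$ such that $y^{\mathsf T}M$ has at least $t$ nonzero entries for every $y\ne0$. To see this, choose the rows greedily. At each step, at most $2^{\ell-1}q^t<2^q$ vectors lie within Hamming distance $t-1$ of the current span.

Choose $m$ tuples $\tau_j\in[n]^q$ independently and uniformly, and set
$$\sigma_j(z)=M(z_{\tau_j(1)},\dots,z_{\tau_j(q)})^{\mathsf T}.$$
For $J\subseteq[m]$ of size $k$, list the $qk$ entries of the tuples indexed by $J$. Call an entry a *repeat* if it equals an earlier entry of the list.

For $1\le k\le4L$, the probability that some $J$ of size $k$ has at least $tk/2$ repeats is at most
$$\binom mk2^{qk}\left(\frac{qk}n\right)^{tk/2}\le\left[eq\,2^{q+\ell}\left(\frac{qk}n\right)^{t/2-1}\right]^k\le(e/12)^k.$$
These bounds sum to less than one. Fix tuples for which no such $J$ exists.

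Now take $1\le|J|\le4L$ and nonzero vectors $y_j$ for $j\in J$. The linear form $\sum_{j\in J}y_j^{\mathsf T}\sigma_j(z)$ sums the variables at $t|J|$ or more entries of the list. If it vanished identically, at least half of those entries would be repeats. So every such form is nonzero, which is equivalent to the required independence. ∎

### 5.3 Densest $k$-Subgraph

*Proof of Corollary 1.4.* Let $\nu$ be the random graph with edge probability $p=1/k$, and let $w(b)=b$. We may take $H=n$ and $d\le n^2$. Set
$$\rho=\frac{c_0}{\log(4n^2)},\qquad L=\left\lfloor\frac{\rho^2k}{25600\,\alpha^2\log^2n}\right\rfloor,\qquad D=4L.$$
With $r=\mathsf{xc}_{\rm psd}(Q)$, it suffices to prove $L+1=O(\log r)$. Taking vertex degrees maps $P_{DkS}$ onto a polytope of dimension $n-1$, so $r^2\ge n-1$. In particular, we may assume $L\ge1$.

A fixed $k$-set spans at most $k/2$ edges in expectation. It spans more than $2k\log n$ edges with probability at most $n^{-2k}$. Thus for $\theta=2\alpha k\log n$ we have $\delta\le n^{-k}\le2^{-4L}$.

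To define $\mu$, choose a uniform $k$-set $S$ and raise the edge probability inside $S$ to $p+\beta$, where $\beta=1/(5\sqrt{kD})$. Let $x$ be the clique on $S$. Then
$$\mathsf{val}_\rho\ge\rho\beta\binom k2\ge\frac{\rho k^{3/2}}{20\sqrt D}\ge2\theta.$$

Consider the basis function indexed by a graph with $j$ edges and $v\le2j$ non-isolated vertices. Its squared planted expectation is at most
$$(k/n)^{2v}\left(\frac{\beta^2}{p(1-p)}\right)^j\le n^{-v}\left(\frac2{25D}\right)^j.$$
There are at most $(n^v/v!)(2ej)^j$ such graphs. Therefore
$$\mathsf{Adv}_D^2\le1+e\sum_{j\ge1}(4e/25)^j\le4.$$
Theorem 1.3(b) gives $2^L=O(n^3r^4)=O(r^{10})$, as required. ∎

### 5.4 Coloring Random Graphs

*Proof of Corollary 1.5.* Assume $\varepsilon<1$. Intersect $Q$ with the unit cube. This can only lower its value and adds at most $2n^2$ to its size. The coordinates of the instance are the $m$ edges, and $w(b)$ counts the occurrences of each pair. Thus $\deg w=1$ and $H=m$.

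To define $\mu$, choose a uniform coloring $z$ with equal color classes, and draw the edges independently from its properly colored pairs. Let $x$ be the vertex of $P_{COL}$ given by $z$. Given $z$, each edge has density $1+\phi_z$ with respect to $\nu$, where
$$\phi_z(u,v)=\frac{1-k\,\mathbf 1[z_u=z_v]}{k-1}.$$
For two independent such colorings $z,z'$, let $\pi_{ij}$ be the fraction of vertices with colors $(i,j)$. Put $\kappa(\pi)=k^2\sum_{i,j}\pi_{ij}^2-1$, which lies in $[0,k-1]$. Then $\mathbb E[\phi_z\phi_{z'}]=\kappa(\pi)/(k-1)^2$, and so
$$\mathsf{Adv}_D^2=\mathbb E_{z,z'}\sum_{j\le D}\binom mj\left(\frac{\kappa(\pi)}{(k-1)^2}\right)^j.\tag{5.3}$$

Let $I(\pi)$ be the relative entropy of $\pi$ from the uniform table, in natural units. There are at most $(n+1)^{k^2}$ tables. By the method of types [CT06], each has probability at most $(n+1)^{2k}e^{-nI(\pi)}$. Here the prefactor pays for conditioning two uniform colorings to be balanced.

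As $\pi$ approaches the uniform table, $I(\pi)=(\frac12+o(1))\kappa(\pi)$. Since $\Delta<(k-1)^2$, there is a constant $\gamma>0$ such that
$$I(\pi)\le\gamma\quad\Longrightarrow\quad I(\pi)\ge\frac{\Delta\,\kappa(\pi)}{2(k-1)^2}.$$
Take $D=\lfloor n/\log^2n\rfloor$. If $I(\pi)\le\gamma$, the inner sum in (5.3) is at most $e^{m\kappa(\pi)/(k-1)^2}\le e^{nI(\pi)}$. Otherwise it is at most $(m+1)^D\le e^{\gamma n}\le e^{nI(\pi)}$. Hence $\mathsf{Adv}_D\le n^{O(1)}$.

Put $\eta=\varepsilon/3$, $\rho=1-\eta$ and $\theta=(1-2\eta)m$. Then $\mathsf{val}_\rho\ge\theta+\eta m$. Condition (a) holds with $L=\Omega(D^{1/5})$, which is much larger than $n^{1/6}$. Theorem 1.3 therefore gives $\delta\ge n^{-O(1)}$.

Changing one edge changes the value over $Q$ by at most one. By the bounded differences inequality, the value is within $\eta m/2$ of its mean except with probability $2e^{-\eta^2m/2}$. The lower bound on $\delta$ forces the mean to be at least $\theta-\eta m/2$. So the value is at least $(1-3\eta)m$ with probability $1-e^{-\Omega(n)}$. ∎

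## 6 Proof of Main Technical Lemma (Lemma 2.1)

### 6.1 Small Noise

Assume condition (a). Put $\eta=1-\rho$, $\tau=\eta/L$ and $T=T_{e^{-\tau}}$. Starting from $F_0=F$, define
$$X_j=TF_{j-1},\qquad F_j=4(X_j-X_j^2)\qquad(1\le j\le L).$$
The map $u\mapsto4(u-u^2)$ sends $[0,1]$ into itself. By induction, all values of $X_j$ and $F_j$ lie between $0$ and $I$ in the psd order. Iterating the identity $TF_{j-1}=X_j^2+F_j/4$ gives
$$T_{e^{-\eta}}F=\sum_{j=1}^L4^{1-j}\,T^{L-j}(X_j^2)+4^{-L}F_L.\tag{6.1}$$

Let $k=\lceil2L(10/\tau)^4\rceil$, so that $k\le D/4$. We have $\|F_{j-1}\|_8\le\sqrt s$. Lemma 4.2, applied in the space of symmetric matrices, gives symmetric $V_j$ of degree at most $k$ with
$$\|X_j-V_j\|_8\le\sqrt s\,4^{-L}.$$
By Proposition 4.4, $\|X_j^2-V_j^2\|_4\le3s4^{-L}$. Define
$$F^*=\sum_{j=1}^L4^{1-j}\,T^{L-j}(V_j^2).$$
This function has psd values and degree at most $D/2$. By (6.1),
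$$\|F^*-T_{e^{-\eta}}F\|_4\le\tfrac43\cdot3s4^{-L}+\sqrt s\,4^{-L}\le3s2^{-L}.$$
Finally $\rho e^\eta\le1$, so $\widetilde F=T_{\rho e^\eta}F^*$ has all the required properties. ∎

### 6.2 Linear Exponent

For a parameter $\lambda\ge1$, let $\psi(b)$ be the row vector with entries $\lambda^{-|y|/2}\chi_y(b)$. It is a tensor product $\psi_1(b_1)\otimes\cdots\otimes\psi_m(b_m)$. Put $\Psi(b)=\psi(b)\otimes I_s$.

**Claim 6.1.** *Let $1<p\le2$ and $0\le2\lambda^2\rho\le p-1$. For every $s$ and every $F:\Omega\to\mathbb S^s_+$, there is a psd matrix $\Sigma$ of order $s|\Omega|$ such that*
$$\Psi(b)\,\Sigma\,\Psi(b)^{\mathsf T}=T_\rho F(b)\quad\text{for all }b,\qquad\operatorname{Tr}\Sigma^p\le\mathbb E\operatorname{Tr}F^p.$$

We first finish the lemma under condition (b). Take
$$\lambda=2^{17}e^{210},\qquad c_0=\frac1{2\lambda^2},\qquad p=1+\frac1{\log(emK/L)}.$$
Claim 6.1 applies, and $\operatorname{Tr}\Sigma^p\le1$ because $\operatorname{Tr}F\le1$. Put $U(b)=\Psi(b)\Sigma^{1/2}$. Then $UU^{\mathsf T}=T_\rho F$, so $\|U(b)\|_F\le1$ for every $b$.

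Let $\Pi_k$ be the coordinate projection onto the blocks with $|y|=k$. For $k>L$, its rank is at most $s\binom mkK^k\le s(emK/L)^k$. By orthonormality and Hölder's inequality,
$$\|U^{=k}\|_2^2=\lambda^{-k}\operatorname{Tr}(\Pi_k\Sigma)\le\lambda^{-k}(\operatorname{rank}\Pi_k)^{1-1/p}\le s\,(2/\lambda)^k.$$
Thus $E=U^{>L}$ satisfies $\|E\|_2^2\le s(2/\lambda)^L$. Proposition 4.1(ii) gives
$$\|E\|_{14}\le\|U\|_{14}+\sum_{k\le L}\|U^{=k}\|_{14}\le1+\sum_{k\le L}e^{14k}\le e^{15L}.$$
By Cauchy–Schwarz and the choice of $\lambda$,
$$\|E\|_8^8\le\|E\|_2\,\|E\|_{14}^7\le\sqrt s\,2^{-8L}.$$
The function $\widetilde F=U^{\le L}(U^{\le L})^{\mathsf T}$ has psd values and degree at most $2L\le D/2$. Proposition 4.4, with $\varepsilon=s^{1/16}2^{-L}$, gives $\|\widetilde F-T_\rho F\|_4\le3s2^{-L}$. This proves Lemma 2.1. ∎

*Proof of Claim 6.1.* We use induction on $m$, with $s$ arbitrary.

**One coordinate.** Put $Y=\mathbb EF$ and $X(b)=T_\rho F(b)=\rho F(b)+(1-\rho)Y$. Expand the symmetric square root as
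$$X(b)^{1/2}=\sum_y\chi_y(b)R_y,$$
where the $R_y$ are symmetric. Let $W$ be the vertical stack of the matrices $\lambda^{|y|/2}R_y$, and set $\Sigma=WW^{\mathsf T}$. Then $\Psi(b)W=X(b)^{1/2}$, which proves the required identity.

Put $V=\sum_{y\ne0}R_y^2$. Orthonormality gives
$$R_0^2+V=\mathbb EX=Y,\qquad V+(R_0-Y^{1/2})^2=\mathbb E\,(X^{1/2}-Y^{1/2})^2.\tag{6.2}$$
The matrix $\Sigma$ has the same nonzero eigenvalues as
$$Z=W^{\mathsf T}W=Y+(\lambda-1)V,$$
and $Z\preceq\lambda Y$ by the first identity in (6.2). Convexity of the trace power, followed by operator monotonicity, yields
$$\operatorname{Tr}Z^p-\operatorname{Tr}Y^p\le p(\lambda-1)\operatorname{Tr}(Z^{p-1}V)\le2\lambda^2\operatorname{Tr}(Y^{p-1}V).\tag{6.3}$$

Next apply Proposition 4.3 to $X(b)$ and $Y$, and average over $b$. The linear term vanishes because $\mathbb EX=Y$. Using the second identity in (6.2), and then convexity once more,
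$$(p-1)\operatorname{Tr}(Y^{p-1}V)\le\mathbb E\operatorname{Tr}X^p-\operatorname{Tr}Y^p\le\rho\big(\mathbb E\operatorname{Tr}F^p-\operatorname{Tr}Y^p\big).\tag{6.4}$$
The last bracket is nonnegative by Jensen's inequality. Since $2\lambda^2\rho\le p-1$, inequalities (6.3) and (6.4) give $\operatorname{Tr}Z^p\le\mathbb E\operatorname{Tr}F^p$.

**Induction step.** Write $b=(b',b_m)$. For each fixed $b'$, apply the one-coordinate case to $F(b',\cdot)$. This gives a larger psd matrix $F'(b')$ with
$$(\psi_m(b_m)\otimes I_s)\,F'(b')\,(\psi_m(b_m)\otimes I_s)^{\mathsf T}=T_\rho^{(m)}F(b',b_m),$$
$$\operatorname{Tr}F'(b')^p\le\mathbb E_{b_m}\operatorname{Tr}F(b',b_m)^p,$$
where $T_\rho^{(m)}$ is noise on the last coordinate.

Apply the induction hypothesis to $F'$ on the first $m-1$ coordinates, obtaining $\Sigma$. Then
$$\operatorname{Tr}\Sigma^p\le\mathbb E\operatorname{Tr}(F')^p\le\mathbb E\operatorname{Tr}F^p.$$
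Multiplication on the left by $\psi_m(b_m)\otimes I_s$, and on the right by its transpose, commutes with noise on $b'$. Applying this operation to the identity for $F'$ gives $\Psi(b)\Sigma\Psi(b)^{\mathsf T}=T_\rho F(b)$. ∎

## A Approximating the Stable Set Polytope

We prove (1.1). Put $a=\lfloor\alpha/2\rfloor$ and $u=\lceil N/a^2\rceil$. Repeatedly remove a stable set with more than $N/a$ vertices, for as long as one exists. Fewer than $a$ sets are removed. Let $W$ be their union.

Let $P'$ be the convex hull of the stable sets outside $W$ that have at most $u$ vertices, and set
$$Q=[0,1]^W\times aP'.$$
Every stable set outside $W$ has at most $N/a$ vertices, so it splits into $a$ possibly empty sets of size at most $u$. Hence $\mathsf{STAB}(G)\subseteq Q$. Each of the two factors of $Q$, extended by zeros, lies in $a\,\mathsf{STAB}(G)$. Hence $Q\subseteq\alpha\,\mathsf{STAB}(G)$. Finally,
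$$\mathsf{xc}(Q)\le2N+\sum_{i\le u}\binom Ni\le2N+(eN/u)^u\le2N+eN(ea^2)^{N/a^2}.$$

## B Proofs of Preliminary Propositions and Lemmas

*Proof of Proposition 3.1.* Write $Q=\pi(\mathbb S^r_+\cap\mathcal L)$, with $\pi$ an affine map and $\mathcal L$ an affine subspace. Pass to the smallest face of $\mathbb S^r_+$ containing the slice. That face is a psd cone of order at most $r$, so we may assume that the slice contains a positive definite matrix.

By semidefinite duality, $a_b(\pi(Y))=\operatorname{Tr}(A_bY)+\gamma_b$ on $\mathcal L$, for some $A_b\succeq0$ and $\gamma_b\ge0$. Choose a preimage $Y_x$ of each vertex $x$ in the slice. Then $A(b)=A_b\oplus\gamma_b$ and $B(x)=Y_x\oplus1$ give a factorization.

Restrict to the span of the ranges of the $B(x)$, and let $s$ be its dimension. Choose a matrix $\bar B$ of maximum determinant in their convex hull. It is positive definite. Replace $A(b)$ by $\bar B^{1/2}A(b)\bar B^{1/2}$ and $B(x)$ by $\bar B^{-1/2}B(x)\bar B^{-1/2}$.

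The maximizer is now $I$, and first-order optimality gives $\operatorname{Tr}B(x)\le s$. Since $I$ is a convex combination of the $B(x)$, we also have $\operatorname{Tr}A(b)\le2$. Divide $A$ by two and multiply $B$ by two. ∎

*Proof of Proposition 4.1.* Fix $u>0$ and $|\phi|\le\pi/2$, and put $t(\zeta)=ue^{i\phi\zeta}$ on the strip $0\le\operatorname{Re}\zeta\le1$. The operators $T_{e^{-t(\zeta)}}$ form a bounded analytic family. When $\operatorname{Re}\zeta=0$, they are averaging operators and contract $L^\infty$. When $\operatorname{Re}\zeta=1$, they contract $L^2$, because $\operatorname{Re}t(\zeta)\ge0$. Stein's interpolation theorem shows that they contract $L^q$ at $\zeta=2/q$. This proves (i).

Every $z$ with $|z|=e^{-q}$ equals $e^{-t}$ for some $t$ with $\operatorname{Re}t=q$ and $|\operatorname{Im}t|\le\pi$. Such a $t$ lies in the sector of (i). Cauchy's formula for the coefficient of $z^k$ in $T_zf$ gives (ii). ∎

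*Proof of Lemma 4.2.* Normalize $\|f\|_8=1$. By duality, it suffices to bound $|h(\tau)|$, where
$$h(t)=\mathbb E\langle T_{e^{-t}}f,g\rangle,$$
$\|g\|_{8/7}\le1$, and $g$ is orthogonal to all functions of degree at most $k$.

Proposition 4.1(i) gives $|h(t)|\le1$ for $|\arg t|\le\pi/8$. On the arc $|t|=10$ of this sector we have $\operatorname{Re}t\ge9$. There, Proposition 4.1(ii) gives
$$|h(t)|\le\sum_{j>k}e^{-9j}e^{8j}\le2^{-k}.$$
On the two bounding rays, $t^4$ is purely imaginary. So the entire function $h(t)\,2^{k(t/10)^4}$ has modulus at most one on the boundary of the truncated sector. The maximum principle at $t=\tau$ proves the lemma. ∎

*Proof of Proposition 4.3.* For $u\ge0$, the weighted arithmetic–geometric mean inequality gives
$$u^p+2(p-1)\sqrt u\ge(2p-1)u.$$
Rearranging and homogenizing, we obtain, for all $u,v\ge0$,
$$(p-1)v^{p-1}(\sqrt u-\sqrt v)^2\le u^p-v^p-pv^{p-1}(u-v).$$
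Take orthonormal eigenbases $(x_i)$ of $X$ and $(y_j)$ of $Y$, with eigenvalues $u_i$ and $v_j$. Apply the scalar inequality to $(u_i,v_j)$, multiply by $\langle x_i,y_j\rangle^2$, and sum over $i,j$. By cyclicity of the trace, the result is the stated inequality. ∎
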